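\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,mathtools}
\usepackage[british]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\K}{\textup K}
\newcommand*{\Cmax}{C^*_\textup{max}}
\newcommand*{\Rips}{\operatorname{Rips}}
\newcommand*{\Prob}{\operatorname{Prob}}
\newcommand*{\Var}{\operatorname{Var}}
\newcommand*{\rad}{\operatorname{rad}}
\newcommand*{\ch}{\operatorname{ch}}
\newcommand*{\supp}{\operatorname{supp}}
\newcommand*{\bH}{\mathbf H}
\newcommand*{\bB}{\mathbf B}
\newcommand*{\bC}{\mathbf C}
\newcommand*{\hot}{\mathbin{\hat\otimes}}
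\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}

\title{Unfolding expanders and the maximal strong Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We give a geometric criterion for rational injectivity of the assembly map
  into the \(\K\)-theory of the full \(C^*\)-algebra of a torsion-free group.
  It applies to groups that contain expanders.  We deduce that a torsion-free
  counterexample must contain an expander with vanishing first
  \(\ell^2\)-Betti number.  We also prove rational injectivity for all
  torsion-free groups that are built from coarsely embeddable groups and
  Osajda's groups by subgroups, extensions, amalgams and HNN extensions.
\end{abstract}

\maketitle

\section{Introduction}

Emerson and Meyer~\cite{EM} use the coarse geometry of a group~\(G\) to
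construct classes that are dual to its assembly map.  These classes have
topological consequences because they pair with \(\K_*(\Cmax G)\).  Here we
study the statement that such pairings are meant to prove, for groups whose
coarse geometry is badly behaved.

The statement in question is the \emph{maximal strong Novikov conjecture}.  It
asserts that the assembly map
\begin{equation}
  \label{eq:assembly}
  \K_*(BG)\otimes\Q\to\K_*(\Cmax G)\otimes\Q
\end{equation}
is injective.  It implies that higher signatures are homotopy invariant and
that higher \(\hat A\)-genera vanish for closed spin manifolds of positive
scalar curvature (\cite{Kasparov,Rosenberg}).  Several neighbouring
conjectures have recently been disproved in preprints.  Rational injectivity
fails for the reduced \(C^*\)-algebra of a torsion-free group (\cite{OA1}) and
for the maximal Roe algebra of a space of bounded geometry (\cite{OA2}), and
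the coarse co-assembly map need not be rationally surjective (\cite{Engel}).
The question whether expanders also obstruct the injectivity
of~\eqref{eq:assembly} remains.

We recall what is known.  The conjecture holds if~\(G\) has a dual-Dirac
morphism, and so under the Carlsson--Pedersen condition (\cite{EM}).  It holds
if~\(G\) embeds coarsely in Hilbert space (\cite{Yu,STY}), if it is an
extension of two such groups (\cite{Deng}), or if it embeds coarsely in a
Banach space with Property~(H) (\cite{KY}).  These embedding hypotheses all
exclude coarsely embedded expanders; for the last one, see~\cite{Braga}.  For
arbitrary groups, the conjecture is known for classes that are detected by
products of cohomology classes of degree at most two (\cite{HS}).  Finally, it
passes to directed colimits.  This settles it for small cancellation groups
with expanders (see \cite{BEL,Yu26}).  But a finitely presented group is a
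retract of a term in any such colimit, so that this device gives nothing new
for it.  Nor does injectivity pass formally to extensions or amalgams, because
the Five Lemma also requires surjectivity.

Our first result restricts the expanders that can cause a failure.  Let
\(f_n\colon X_n\to G\) be an expander in~\(G\), with images \(Z_n=f_n(X_n)\)
(Definition~\ref{def:expander}).  Its \emph{first \(\ell^2\)-Betti number} is
\begin{equation}
  \label{eq:betti}
  \beta_1\defeq\inf_{R\gg0}\ \liminf_{n\to\infty}\
  \frac{\operatorname{rank}\bigl(H_1(X_n;\Q)\to H_1(\Rips_RZ_n;\Q)\bigr)}
  {\abs{Z_n}}.
\end{equation}
It is at least~\(1/2\) for isometrically embedded graphs of minimal degree at
least three and girth tending to infinity.  Theorem~\ref{the:betti} asserts:
\emph{a countable torsion-free group satisfies the maximal strong Novikov
  conjecture unless it contains an expander with \(\beta_1=0\).}

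Our second result concerns concrete groups.  Call~\(Q\) a \emph{free limit} if
it is the colimit of a sequence of surjections \(Q_1\to Q_2\to\dotsb\) of
countable groups that embed coarsely in Hilbert space, such that the kernels
of the maps \(Q_i\to Q\) are locally free.  Coarsely embeddable groups are
free limits.  So are Osajda's groups with isometrically embedded expanders
(Example~\ref{exa:Osajda}).  Let~\(\mathfrak M\) be the smallest class of
countable groups that contains all free limits, is closed under subgroups and
extensions, and contains each countable group that acts on a tree with vertex
stabilisers in~\(\mathfrak M\).  Theorem~\ref{the:class} asserts: \emph{all
  torsion-free groups in~\(\mathfrak M\) satisfy the maximal strong Novikov
  conjecture.}  This covers extensions of one Osajda group by another, and
amalgams of such groups over arbitrary subgroups.  It also covers the finitely
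presented groups with expanders that come from Higman's embedding theorem,
together with all their subgroups.

Both results follow from one criterion, Theorem~\ref{the:criterion}.  Its
proof does not produce a dual-Dirac morphism.  We write a class in the kernel
of~\eqref{eq:assembly} as a disc of invertible matrices over~\(\C G\) and take
a high tensor power, with its cyclic symmetry.  This gives operators
on~\(G^N\) that almost commute with functions of the empirical measure of a
point of~\(G^N\).  We want to cut them down to a neighbourhood of the
diagonal.  An equivariant Clifford potential does this wherever the empirical
measure is not concentrated, so that only expanders are in the way.  We remove
them by passing to covering spaces that are defined on most of the expander,
but not on all of~\(G\).  This step needs the full \(C^*\)-algebra.  The
outcome is a disc of finite invertible matrices.  The Chern character of its
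boundary, twisted by the cyclic shift, recovers the original homology class.

Several ingredients are borrowed.  The relation between cyclic tensor powers
and Adams operations is due to Atiyah~\cite{Atiyah}.  Covering spaces of
expanders of large girth are the main tool of Willett and Yu~\cite{WY}, who
prove the maximal coarse Baum--Connes conjecture for such graphs.  We use
Kasparov's operator on a non-positively curved manifold~\cite{Kasparov}, and
we deform a proper action to a trivial one as Higson and Kasparov do
in~\cite{HK}.

We do not settle the conjecture for all groups.  Our results are rational,
they assume torsion-freeness, and they say nothing about expanders that have
no suitable covering spaces.

\section{Preliminaries}

\subsection{Concentrated measures}

A probability measure~\(\mu\) on the vertices of a graph is
\emph{\(K\)-concentrated} if \(\Var_\mu(f)\le K\) for all bounded functions~\(f\)
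that change by at most~\(1\) along edges.  By truncation, the same bound holds
for unbounded such~\(f\).  The distance to a subset~\(A\) gives
\begin{equation}
  \label{eq:cheb}
  \mu(A)\,\mu(A')\,d(A,A')^2\le K
\end{equation}
for all sets \(A,A'\) of positive measure.  In particular, \(\mu\) is carried
by one connected component.

\begin{lemma}
  \label{lem:density}
  Given \(K\) and~\(d\), there is \(C\ge1\) such that for each
  \(K\)-concentrated measure~\(\mu\) on a graph of degree at most~\(d\) there
  is \(M>0\) with
  \[
  \mu\{x\mid 1/(CM)\le\mu(x)\le C/M\}>9/10.
  \]
\end{lemma}

\begin{proof}
  We may assume that the graph is connected.  Let
  \(\mu^*(x)\defeq\max_y\mu(y)(2d)^{-d(x,y)}\).  Then \(\mu\le\mu^*\) and
  \(\sum_x\mu^*(x)\le2\).  So the set where \(\mu<\mu^*/40\) has measure at
  most \(1/20\).  The function \(\log\mu^*\) is \(\log(2d)\)-Lipschitz.  Now
  apply Chebyshev's inequality to it.
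\end{proof}

The next lemma is a weighted form of the usual way to find an expander in a
graph without small separators (compare~\cite{Hume}).  For \(A\subseteq X\),
let \(\partial_XA\) be the set of points of \(X\setminus A\) with a neighbour
in~\(A\).

\begin{lemma}
  \label{lem:extract}
  Let~\(\mu\) be a probability measure with full support on a finite
  graph~\(X_0\).  Suppose that any two sets of measure at least \(1/4\) have
  distance at most~\(1\).  Then there is \(X\subseteq X_0\) with
  \(\mu(X)\ge3/4\) such that \(\mu(\partial_XA)\ge\mu(A)/10\) for all
  \(A\subseteq X\) with \(\mu(A)\le\mu(X)/2\).
\end{lemma}

\begin{proof}
  Let~\(A_0\) be maximal with \(\mu(A_0)\le1/4\) and
  \(\mu(\partial_{X_0}A_0)\le\mu(A_0)/10\), and let \(X\defeq X_0\setminus
  A_0\).  Suppose that \(A\subseteq X\) violates the assertion.  Then
  \(A_1\defeq A_0\cup A\) satisfies
  \(\mu(\partial_{X_0}A_1)\le\mu(A_1)/10\), so that \(1/4<\mu(A_1)\le5/8\).
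  The complement of \(A_1\cup\partial_{X_0}A_1\) has measure at least
  \(5/16\) and distance at least~\(2\) from~\(A_1\).  This is impossible.
\end{proof}

We equip countable groups with proper left invariant metrics.

\begin{lemma}
  \label{lem:Hilbert}
  Let~\(Q\) be a countable group that embeds coarsely in Hilbert space, and
  let \(L>0\).  There is \(\delta>0\) such that each finitely supported
  probability measure on~\(Q\) with atoms of mass at most~\(\delta\) admits two
  sets of measure at least \(1/4\) at distance greater than~\(L\).
\end{lemma}

\begin{proof}
  Suppose that~\(\mu\) admits no such sets.  Join points of its support at
  distance at most~\(L\), and take~\(X\) as in Lemma~\ref{lem:extract}.  Let
  \(f\colon X\to\R\) have median~\(m\).  Integration over the level sets
  of~\(f\) gives
  \[
  \int_X\abs{f-m}\,\textup d\mu\le
  10\int_X\sum_{y\sim x}\abs{f(x)-f(y)}\,\textup d\mu(x).
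  \]
  Hilbert space embeds isometrically in~\(L^1\).  So a fixed coarse
  embedding~\(F\) satisfies
  \(\iint_{X\times X}\norm{F(x)-F(y)}\,\textup d\mu\,\textup d\mu\le C\),
  with~\(C\) independent of~\(\mu\).  Hence a ball of bounded radius has
  measure at least \(1/4\).  This bounds the largest atom from below.
\end{proof}

\subsection{Unfoldable groups}

Let~\(G\) be a torsion-free group with a finite symmetric generating
set~\(S\).  We view it as a graph in the usual way.  Give \(\Prob(G)\) the
\(\ell^1\)-metric; the left action of~\(G\) on it is free and proper.  Let
\[
\rad(\mu)\defeq\min_{g\in G}\int d(g,x)\,\textup d\mu(x),\qquad
P_\rho\defeq\{\mu\in\Prob(G)\mid\rad(\mu)\le\rho\}.
\]
The set~\(P_\rho\) is closed and \(G\)-compact.  If~\(\mu\) is
\(K\)-concentrated, then the function \(d(g,\cdot)\) shows that
\begin{equation}
  \label{eq:atoms}
  \mu(g)\rad(\mu)^2\le K\qquad\text{for all }g\in G.
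\end{equation}

A \emph{connection} with values in a group~\(\Gamma\) is a family
\(\theta(x,y)\in\Gamma\) for \(x,y\in G\) with \(d(x,y)\le1\), such that
\(\theta(x,x)=1\) and \(\theta(y,x)=\theta(x,y)^{-1}\).  It is
\emph{\(R\)-flat on \(W\subseteq G\)} if its holonomy is trivial around each
loop in each ball of radius~\(R\) with centre in~\(W\).  It defines a covering
graph~\(G_\theta\) with vertices \(G\times\Gamma\), where \((y,\gamma)\) is
joined to \((x,\theta(x,y)\gamma)\).  We call~\(\theta\) \emph{admissible}
if~\(\Gamma\) is a finite power of the free group~\(F_2\) and
\(\theta(x,y)=1\) for all but finitely many pairs.

\begin{definition}
  \label{def:unfoldable}
  We call \((G,S)\) \emph{unfoldable} if for all \(K,R\ge1\) there are
  \(\rho\ge3\) and a \(G\)-equivariant map \(\mu\mapsto W(\mu)\subseteq G\) on
  \(\Prob(G)\) with \(\mu(W(\mu))\ge1/2\), with the following property.  Each
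  \(K\)-concentrated~\(\mu\) with \(\rad(\mu)\ge\rho-1\) has a
  neighbourhood~\(U\) and an admissible connection~\(\theta\) such that, for
  all \(\mu'\in U\),
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item \(\theta\) is \(R\)-flat on \(W(\mu')\);
  \item no \(K\)-concentrated measure on~\(G_\theta\) projects to~\(\mu'\).
  \end{enumerate}
\end{definition}

A useful choice for \(W(\mu)\) is the smallest set \(D(\mu)\) of the form
\(\{x\mid\mu(x)\ge s\}\) that has measure at least \(9/10\).  Let
\(Z=\{x\mid\mu(x)\ge s\}\) with \(s>0\) and \(\mu(Z)>9/10\).  Then
\begin{equation}
  \label{eq:window}
  D(\mu')\subseteq Z\qquad\text{for all }\mu'\text{ near }\mu,
\end{equation}
because~\(Z\) is a superlevel set of~\(\mu'\) as well.

\subsection{Twisting by connections}

For \(u=\sum u_gg\in M_n(\C G)\), let
\[
h=h_u\defeq\begin{pmatrix}0&u^*\\u&0\end{pmatrix},\qquad
h(x,y)\defeq h_{x^{-1}y}.
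\]
The entries \(h(x,y)\) are odd operators on the graded space~\(\C^{n|n}\).  We
fix a compact set~\(\mathcal U\) of elements~\(u\) that are supported in
\(S\cup\{1\}\) and satisfy \(h_u^2\ge1/2\) in \(M_{2n}(\Cmax G)\).  Choose
\(\kappa\ge1\) with \(\sum_g\norm{h_g}\le\kappa\) for all \(u\in\mathcal U\).
If a connection~\(\theta\) takes values in the even unitaries on a graded
Hilbert space~\(\mathcal K\), then the kernel \(h(x,y)\otimes\theta(x,y)\)
defines an odd self-adjoint operator~\(h^\theta\) on
\(\ell^2G\otimes\C^{n|n}\hot\mathcal K\).

The following lemma is the only place where we need the full \(C^*\)-norm.

\begin{lemma}
  \label{lem:gap}
  There is~\(R\) such that \((h_u^\theta)^2\ge\frac18 1_W-\frac1{100}\)
  whenever \(u\in\mathcal U\) and~\(\theta\) is \(R\)-flat on~\(W\).
\end{lemma}

\begin{proof}
  A self-adjoint matrix over~\(\C G\) that is positive and invertible over
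  \(\Cmax G\) is a finite sum of Hermitian squares over~\(\C G\)
  (see~\cite{Ozawa}).  Write \(h^2-1/3=\sum b_l^*b_l\).  Twist matrices of
  any propagation by parallel transport along chosen geodesics.  Let
  \(R_0\ge2\) be at least twice the propagation of each~\(b_l\), and
  let~\(\theta\) be \(R_0\)-flat on the support of~\(\xi\).  Then
  \(\langle\xi,(b^*b)^\theta\xi\rangle=\norm{b^\theta\xi}^2\) for \(b=h\) and
  \(b=b_l\).  Hence \(\norm{h^\theta\xi}^2\ge\norm\xi^2/3\).  Since
  \(\norm{h^\theta-(h')^\theta}\le\sum_g\norm{h_g-h'_g}\) and~\(\mathcal U\) is
  compact, one~\(R_0\) gives \(\norm{h^\theta\xi}\ge\norm\xi/2\) for all
  \(u\in\mathcal U\) and all such~\(\xi\).

  Let \(R\defeq R_0+10\kappa\) and
  \(\chi\defeq\max\{0,1-d(\cdot,W)/(10\kappa)\}\).  Then
  \(\norm{[h^\theta,\chi]}\le1/10\).  So
  \(\norm{\chi\xi}/2\le\norm{h^\theta\xi}+\norm\xi/10\) for all~\(\xi\).  Now
  square this inequality.
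\end{proof}

\section{Invertible operators from tensor powers}

We keep \(G\), \(S\) and~\(\mathcal U\) as above.  For \(x\in G^N\), let
\(\mu_x\defeq\frac1N\sum_i\delta_{x_i}\).  The group~\(G\) acts diagonally
on~\(G^N\).  Let \(\R^N_0\subseteq\R^N\) consist of the vectors with sum zero.
We write~\(\sigma\) for the cyclic shift on \(G^N\), on~\(\R^N_0\), and on
graded tensor powers.  Odd operators on different factors of a graded tensor
product anticommute.

The following lemma contains the analysis that we need.

\begin{lemma}
  \label{lem:main}
  Let \((G,S)\) be unfoldable.  There are \(\rho\ge3\), \(q\in\mathbb N\), and
  an odd self-adjoint operator~\(B\) with compact resolvent and index~\(1\) on
  a graded Hilbert space~\(\mathcal K\), such that the following holds for all
  large~\(N\).  Let \(X_N\defeq\{x\in G^N\mid\mu_x\in P_\rho\}\),
  let~\(\Lambda_N\) be the complexified exterior algebra of
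  \(\R^q\otimes\R^N_0\), and let
  \[
  \mathcal H_N\defeq\ell^2(G\backslash X_N)\otimes
  (\C^{n|n}\hot\mathcal K)^{\hot N}\hot\Lambda_N,\qquad
  \bB\defeq\sum_{i=1}^NB_i,
  \]
  where~\(B_i\) acts on the \(i\)th copy of~\(\mathcal K\).  There are bounded
  odd self-adjoint operators \(\bC\) and \(\bH(u)\) for \(u\in\mathcal U\)
  on~\(\mathcal H_N\) that commute with~\(\sigma\), such that
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item \(\bC\) is multiplication by a function of~\(x\) with values in the
    operators on \(\mathcal K^{\hot N}\hot\Lambda_N\), and it vanishes where
    \(\mu_x\in P_1\);
  \item \(\bH(u)\) is a sum of~\(N\) terms, of which the \(i\)th changes
    only~\(x_i\) and has the kernel \(h_u(x_i',x_i)\otimes T_i(x',x)\) on the
    \(i\)th tensor factor; here \(T_i(x',x)\) is an even contraction
    on~\(\mathcal K\) that does not depend on~\(u\), and it equals~\(1\) if
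    \(\mu_x,\mu_{x'}\in P_1\);
  \item \(\norm{(\bH(u)+\bB+\bC)\xi}^2\ge N\norm\xi^2/200\) for all~\(\xi\) in
    the domain of~\(\bB\).
  \end{enumerate}
\end{lemma}

Notice that \(G\backslash X_N\) is a finite set.

\begin{proof}
  Let \(\varepsilon\defeq10^{-4}/\kappa\) and \(K\defeq\varepsilon^{-2}\), and
  take~\(R\) from Lemma~\ref{lem:gap}.  Definition~\ref{def:unfoldable}
  provides \(\rho\) and~\(W\).  All further choices are made before~\(N\).
  Implied constants may depend on them, but not on \(N\) or~\(u\).

  We will use the following observation twice.  If \(\mu_k\to\mu\) in
  \(\Prob(G)\) and the variances of \(d(g,\cdot)\) for the~\(\mu_k\) are
  bounded, then its second moments are bounded, and hence
  \begin{equation}
    \label{eq:means}
    \int d(g,x)\,\textup d\mu_k(x)\to\int d(g,x)\,\textup d\mu(x).
  \end{equation}

  \emph{Step 1: a continuous family of connections.}
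  Let~\(\Sigma\) be the set of \(K\)-concentrated measures with
  \(\rho-1\le\rad\le\rho\).  It is closed by~\eqref{eq:means}, and hence
  \(G\)-compact.  Choose finitely many open balls~\(U_a\) with
  connections~\(\theta_a\) as in Definition~\ref{def:unfoldable}.  We arrange
  that each~\(U_a\) is disjoint from~\(P_1\) and from its own translates, and
  that the translates of the concentric balls~\(U_a'\) of one third of the
  radius cover~\(\Sigma\).  Let \(t_a\colon\Prob(G)\to[0,1]\) be Lipschitz,
  equal to~\(1\) on~\(U_a'\), and supported in the concentric ball of half the
  radius of~\(U_a\).

  Choose a path of homomorphisms \(\varrho_t\colon F_2\to\textup{PSL}_2(\R)\)
  such that~\(\varrho_0\) is trivial and~\(\varrho_1\) gives a free and proper
  action on the hyperbolic plane.  If~\(\theta_a\) has values in
  \(\Gamma_a=F_2^{k_a}\), let~\(V_a\) be the product of~\(k_a\) hyperbolic
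  planes.  Let \(V\defeq\prod_aV_a\).  For \(\mu\in\Prob(G)\), define a
  connection~\(\theta_\mu\) with values in the isometry group of~\(V\) as
  follows.  Its component on~\(V_a\) is
  \[
  \varrho_{t_a(g^{-1}\mu)}\bigl(\theta_a(g^{-1}x,g^{-1}y)\bigr)
  \qquad\text{if }\mu\in gU_a,
  \]
  and it is trivial if \(\mu\notin GU_a\).  This family is equivariant.  It is
  uniformly continuous in~\(\mu\), uniformly in \((x,y)\), and its values lie
  in a compact set of isometries.  The connection~\(\theta_\mu\) is \(R\)-flat
  on \(W(\mu)\), and it is trivial for~\(\mu\) within a fixed positive distance
  of~\(P_1\).

  We call a function~\(f\) on \(G\times V\) \emph{adapted to~\(\mu\)} if it is
  Lipschitz in the second variable, uniformly in the first, and
  \[
  \abs{f(x,\theta_\mu(x,y)w)-f(y,w)}\le1
  \qquad\text{whenever }d(x,y)\le1,\ w\in V.
  \]
  We claim: if \(\nu_0\in\Prob(G\times V)\) has marginal \(\mu_0\in\Sigma\),
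  then there is a bounded function~\(f\) with \(\Var_{\nu_0}(f)>K\) that is
  adapted to all~\(\mu\) near~\(\mu_0\).

  We may assume \(\mu_0\in U_a'\), and we look for~\(f\) on \(G\times V_a\).
  Let~\(\Gamma_a\) act through~\(\varrho_1\).  If the image of~\(\nu_0\) in
  \(\Gamma_a\backslash V_a\) is not a point mass, then a large multiple of a
  suitable bounded Lipschitz function on \(\Gamma_a\backslash V_a\) will do.
  Otherwise, the image of~\(\nu_0\) in \(G\times V_a\) is carried by
  \(G\times\Gamma_aw_0\cong G_{\theta_a}\) for some~\(w_0\).  It is not
  \(K\)-concentrated.  So there is a bounded \(1\)-Lipschitz function~\(f_0\)
  on~\(G_{\theta_a}\) of variance greater than~\(K\).  Put
  \(f(x,\gamma w)\defeq\zeta(w)f_0(x,\gamma)\) for~\(w\) in a small ball
  around~\(w_0\), and extend by zero.  Here \(0\le\zeta\le1\) is a smooth bump
  function in that ball with \(\zeta(w_0)=1\).  This proves the claim.

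  \emph{Step 2: the potential.}
  Fix \(o\in V\) and let \(r(w)\defeq d(o,w)\).  Choose \(\alpha>0\) with
  \(\alpha\,d(o,\gamma o)\le\varepsilon\) for all values~\(\gamma\) of
  the~\(\theta_\mu\).  We metrise weak convergence on \(\Prob(G\times V)\) by
  duality with the functions that are bounded by~\(1\) and \(1\)-Lipschitz
  in~\(w\).  Let~\(\mathcal N\) be the set of~\(\nu\) with marginal
  in~\(P_\rho\) and \(\alpha^2\int r^2\,\textup d\nu\le4\).  It is
  \(G\)-compact.

  For each \(\nu_0\in\mathcal N\) with marginal~\(\mu_0\), there is a
  function~\(f\), adapted to all~\(\mu\) near~\(\mu_0\), such that
  \begin{equation}
    \label{eq:variance}
    \Var_\nu(f)\ge K\quad\text{for all }\nu\text{ near }\nu_0
    \text{ whose marginal has radius at least }\rho-1.
  \end{equation}
  If~\(\mu_0\) is not \(K\)-concentrated, take a suitable bounded function
  on~\(G\).  If \(\mu_0\in\Sigma\), use the claim in Step~1.  If
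  \(\rad(\mu_0)<\rho-1\), take \(f(x,w)\defeq d(g,x)\) with~\(g\) realising
  \(\rad(\mu_0)\), and use~\eqref{eq:means}.

  By compactness, we get measures \(\nu_1,\dotsc,\nu_q\), functions~\(f_b\),
  radii~\(s_b\), and Lipschitz functions \(\varphi_b\ge0\) on
  \(\Prob(G\times V)\) with the following properties.  The function~\(f_b\)
  satisfies~\eqref{eq:variance} on the \(s_b\)-ball around~\(\nu_b\), and this
  ball contains \(\supp\varphi_b\).  The \(2s_b\)-ball is disjoint from its
  translates, and~\(f_b\) is adapted to all~\(\mu\) within \(2s_b\) of the
  marginal of~\(\nu_b\).  Finally, \(\sum_{b,g}\varphi_b(g^{-1}\nu)^2\le1\),
  with equality on~\(\mathcal N\).

  Let~\(\pi_N\) be the nearest point projection from~\(\R^N\) onto the ball of
  radius~\(\sqrt N\) in~\(\R^N_0\).  Let
  \([t]\defeq\min\{1,\max\{0,t\}\}\).  For \((x,w)\in G^N\times V^N\), with
  \(\nu\defeq\frac1N\sum\delta_{(x_i,w_i)}\), define
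  \[
  \Phi_b(x,w)\defeq[\rad(\mu_x)-\rho+2]\sum_{g\in G}\varphi_b(g^{-1}\nu)\,
  \pi_N\Bigl(\bigl(\varepsilon f_b(g^{-1}x_i,w_i)\bigr)_{i=1}^N\Bigr).
  \]
  At most one summand is non-zero.  The map
  \(\Phi=(\Phi_b)\colon G^N\times V^N\to\R^q\otimes\R^N_0\) is \(G\)-invariant
  and \(\sigma\)-equivariant, and it vanishes if \(\mu_x\in P_1\).  It is
  Lipschitz in each~\(w_i\) with constant \(O(1)\).  The squared length of the
  vector \(\pi_N(\dotsb)\) above is
  \(N\min\{1,\varepsilon^2\Var_{g^{-1}\nu}f_b\}\).  We distinguish the cases
  \(\nu\in\mathcal N\) and \(\nu\notin\mathcal N\) and get
  \begin{equation}
    \label{eq:shell}
    \frac{\alpha^2}2\sum_ir(w_i)^2+\abs{\Phi(x,w)}^2\ge N
    \qquad\text{if }\rho-1\le\rad(\mu_x)\le\rho.
  \end{equation}
  Now let \((x',w')\) arise from \((x,w)\) by moving one~\(x_i\) along an edge
  and replacing~\(w_i\) by \(\theta_\mu(x_i',x_i)w_i\), where
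  \(\norm{\mu-\mu_x}\le\min_bs_b/2\).  Then \(\nu\) and \(\rad(\mu_x)\) change
  by \(O(1/N)\).  The argument of~\(\pi_N\) in each relevant summand changes by
  at most~\(\varepsilon\).  Hence
  \begin{equation}
    \label{eq:slow}
    \abs{\Phi(x',w')-\Phi(x,w)}\le\varepsilon+O(N^{-1/2}).
  \end{equation}

  \emph{Step 3: the operators \(B\) and~\(\bC\).}
  Let~\(c(v)\) denote the sum of exterior and interior multiplication
  by~\(v\).  Let~\(\mathcal K\) be the space of \(L^2\)-forms on~\(V\), graded
  by parity, and let
  \[
  B\defeq\beta(\textup d+\textup d^*)+\alpha\,c(r\,\textup dr),\qquad
  \bC\defeq c(\Phi),
  \]
  where \(\beta>0\) and \(c(\Phi)\) acts on~\(\Lambda_N\).  The Hessian
  of~\(r^2\) is \(O(1+r)\).  So
  \(B^2=\beta^2\Delta+\alpha^2r^2+\alpha\beta\,O(1+r)\), and~\(B\) has compact
  resolvent.  It represents the product of the dual-Dirac and Dirac elements
  of~\(V\), and thus has index~\(1\) (\cite{Kasparov}).  We fix~\(\beta\) so
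  small that, for all~\(N\),
  \begin{equation}
    \label{eq:B}
    B^2\ge\alpha^2r^2/2-\varepsilon,\qquad
    \norm{\bB\bC+\bC\bB}\le\varepsilon N.
  \end{equation}
  The second estimate uses the Lipschitz bound for~\(\Phi\) in the~\(w_i\).
  The inverse exponential maps of~\(V\) are \(1\)-Lipschitz.  So each
  value~\(\gamma\) of the~\(\theta_\mu\) satisfies
  \begin{equation}
    \label{eq:gammaB}
    \norm{[\gamma,B]}\le\alpha\,d(o,\gamma o)\le\varepsilon.
  \end{equation}

  \emph{Step 4: the operator~\(\bH\).}
  The isometry group of~\(V\) acts strongly continuously on~\(\mathcal K\), and
  \((1+B^2)^{-1/2}\) is compact.  So there is \(\delta>0\) with
  \begin{equation}
    \label{eq:close}
    (h^{\theta_\mu}-h^{\theta_{\mu'}})^2\le\varepsilon^2(1+B^2)
    \qquad\text{if }\norm{\mu-\mu'}\le2\delta.
  \end{equation}
  We also require that \(\delta\le1/6\) and \(\delta\le\min_bs_b/4\),
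  that~\(\theta_\mu\) is trivial within~\(\delta\) of~\(P_1\), and that
  \(5\delta\)-balls with centre in~\(P_{\rho+1}\) are disjoint from their
  translates.  Choose equivariant families of points \(m_k\in P_{\rho+1}\) and
  Lipschitz functions \(\psi_k\ge0\) on \(\Prob(G)\), indexed by a free
  \(G\)-set with finitely many orbits.  We want~\(\psi_k\) to be supported
  within~\(\delta\) of~\(m_k\), and \(\sum\psi_k^2\le1\), with equality
  on~\(P_{\rho+1}\).  We view~\(\psi_k\) as a function of \(x\in G^N\)
  through~\(\mu_x\).  Let
  \[
  \bH_k\defeq\sum_{i=1}^N(h^{\theta_{m_k}})_i,\qquad
  \bH\defeq\frac12\sum_k(\psi_k^2\bH_k+\bH_k\psi_k^2).
  \]
  The kernel of~\(\bH\) is \(G\)-invariant.  So~\(\bH\) acts on vector-valued
  \(\ell^2\)-functions on \(G\backslash G^N\), as do \(\bB\) and~\(\bC\).  We
  let \(\bH(u)\) be its compression to~\(\mathcal H_N\).  Then (a) and~(b)
  hold.

  We apply the Schur test to each of the~\(N\) terms of~\(\bH\).  By
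  \eqref{eq:gammaB} and~\eqref{eq:slow},
  \begin{equation}
    \label{eq:anti}
    \norm{\bH\bB+\bB\bH}\le\kappa\varepsilon N,\qquad
    \norm{\bH\bC+\bC\bH}\le\kappa\varepsilon N+O(\sqrt N).
  \end{equation}
  Similarly, a function of~\(x\) that changes by \(O(1/N)\) when one coordinate
  moves along an edge has commutators of norm \(O(1)\) with \(\bH\)
  and~\(\bH_k\).

  \emph{Step 5: the lower bound.}
  Let~\(\xi\) be supported in \(G\backslash X_N\) and in the domain of~\(\bB\).
  For each index~\(l\), we view \(\xi_l\defeq\psi_l\xi\) as a function
  on~\(G^N\).  We have \(\norm\xi^2=\sum\norm{\xi_l}^2\) and
  \(\norm{\bH\xi}^2=\sum\norm{\psi_l\bH\xi}^2\), where~\(l\) runs through orbit
  representatives.  Commuting the functions~\(\psi_k\) past the operators, we
  get
  \begin{equation}
    \label{eq:local}
    \psi_l\bH\xi=\bH_l\xi_l+\sum_k\psi_k(\bH_k-\bH_l)\psi_k\xi_l+O(\norm\xi).
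  \end{equation}
  The~\(N\) terms of~\(\bH_l\) anticommute, so that~\(\bH_l^2\) is the sum of
  their squares.  On the support of~\(\xi_l\), at least \(N/3\) coordinates lie
  in \(W(m_l)\).  Lemma~\ref{lem:gap} yields
  \[
  \norm{\bH_l\xi_l}^2\ge\Bigl(\frac1{24}-\frac1{100}\Bigr)N\norm{\xi_l}^2
  \ge\frac N{36}\norm{\xi_l}^2.
  \]
  The~\(N\) terms of \(\bH_k-\bH_l\) anticommute as well.  So~\eqref{eq:close}
  gives \((\bH_k-\bH_l)^2\le\varepsilon^2(N+\bB^2)\) if \(\psi_k\psi_l\neq0\).
  Hence the sum over~\(k\) in~\eqref{eq:local} has squared norm at most
  \[
  \sum_k\norm{(\bH_k-\bH_l)\psi_k\xi_l}^2
  \le\varepsilon^2\bigl(N\norm{\xi_l}^2+\norm{\bB\xi_l}^2\bigr).
  \]
  Summing over~\(l\), we find for large~\(N\) that
  \begin{equation}
    \label{eq:bulk}
    \norm{\bH\xi}+\varepsilon\norm{\bB\xi}\ge\sqrt N\norm\xi/7.
  \end{equation}

  It remains to deal with the compression.  Let \(\norm\xi=1\) and
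  \[
  e\defeq\norm{\bH(u)\xi}^2+\norm{\bB\xi}^2+\norm{\bC\xi}^2,\qquad
  \chi(x)\defeq[\rho-\rad(\mu_x)].
  \]
  We have \(\norm{\bH(u)\xi}\ge\norm{\chi\bH\xi}\ge\norm{\bH\chi\xi}-O(1)\).
  If \(\norm{\chi\xi}^2\ge1/2\), then~\eqref{eq:bulk} for~\(\chi\xi\) gives
  \(e\ge N/100\) for large~\(N\).  Otherwise, at least half of the mass
  of~\(\xi\) lies where \(\rad(\mu_x)\ge\rho-1\).  The operators
  \(\bB^2=\sum B_i^2\) and \(\bC^2=\abs\Phi^2\) do not change~\(x\).  So
  \eqref{eq:shell} and~\eqref{eq:B} give \(e\ge(1-\varepsilon)N/2\) in this
  case.  Finally, \eqref{eq:B} and~\eqref{eq:anti} show that
  \[
  \norm{(\bH(u)+\bB+\bC)\xi}^2\ge e-3\kappa\varepsilon N-O(\sqrt N)\ge N/200
  \]
  for large~\(N\).
\end{proof}

\section{Computation of the twisted Chern character}

We now apply Lemma~\ref{lem:main} to a null-homotopy of an index class.

\begin{theorem}
  \label{the:criterion}
  Let~\(G\) be a torsion-free group.  Suppose that each finitely generated
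  subgroup is unfoldable for each finite symmetric generating set.  Then the
  assembly map~\eqref{eq:assembly} is injective.
\end{theorem}

\begin{proof}
  Take a class of degree \(j_0\in\{0,1\}\) in the kernel.  Framed bordism and
  homology agree rationally.  So a non-zero multiple of our class is
  represented by a map \(M=\bigsqcup_dM_d\to BG\), where the~\(M_d\) are
  finitely many closed stably framed manifolds of distinct dimensions
  \(d\equiv j_0\bmod2\).  We may assume that its index in \(\K_*(\Cmax G)\) is
  zero.  We must show that each~\([M_d]\) vanishes in \(H_d(BG;\Q)\).

  \emph{Step 1: a disc of invertibles.}
  Let \(\tilde M\to M\) be the associated \(G\)-covering.  Choose a finite good
  cover \(O_1,\dotsc,O_p\) of~\(M\), locally constant \(G\)-maps
  \(g_j\colon\tilde M|_{O_j}\to G\), and smooth functions \(\phi_j\ge0\)
  supported in~\(O_j\) with \(\sum\phi_j^2=1\).  The Mishchenko line bundle is
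  given by the projection \(e=(\phi_j\phi_l\,g_j^{-1}g_l)_{j,l}\).  Embed~\(M\)
  in a large sphere~\(S^m\) with \(m\equiv j_0+1\bmod2\), with disjoint framed
  tubular neighbourhoods \(M_d\times\R^{m-d}\).  Let
  \(b_d\colon\R^{m-d}\to\textup U(a)\) be smooth, equal to~\(1\) outside a
  compact set, and represent the Bott generator of \(\K^1(\R^{m-d})\).  Define
  \[
  u\defeq1+e\otimes(b_d-1)\quad\text{on }M_d\times\R^{m-d},\qquad
  u\defeq1\quad\text{elsewhere on }S^m.
  \]
  This is the topological description of the index: the reduced class of~\(u\)
  corresponds to the index of~\(M\) under Bott periodicity.  So after
  stabilising, \(u\) extends to a unitary family on the disc~\(D^{m+1}\).  We
  stabilise by adding indices~\(j\) with \(\phi_j=0\), and put \(n\defeq pa\).

  Approximation gives a smooth extension \(u\colon D^{m+1}\to M_n(\C G)\) with
  \(h_u^2\ge1/2\) and with supports in a fixed finite symmetric set~\(S\).  We
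  include the values of all \(g_j^{-1}g_l\) in~\(S\).  Full group
  \(C^*\)-algebras of subgroups embed isometrically, so that we may
  replace~\(G\) by the subgroup generated by~\(S\).  We apply
  Lemma~\ref{lem:main} to \(\mathcal U\defeq u(D^{m+1})\), which
  contains~\(1\).  We take~\(N\) odd.

  \emph{Step 2: reduction to finite dimensions.}
  Let~\(Y\) be a point if \(j_0=0\) and a circle if \(j_0=1\).  Take a vector
  bundle on the compact space \((G\backslash P_\rho)\times Y\).  By the
  Stone--Weierstra\ss\ Theorem, it is the range of a projection-valued function
  \(F(\mu,y)\in M_l(\C)\) that is Lipschitz, and smooth in~\(y\) and on
  finite-dimensional simplices of measures.  Multiplication by \(F(\mu_x,y)\)
  on \(\mathcal H_N\otimes\C^l\) commutes with \(\bB\), \(\bC\) and~\(\sigma\).
  Its commutator with \(\bH(u)\) is \(O(1)\) by Lemma~\ref{lem:main}.(b).  So
  the compression of \(\bH(u)+\bB+\bC\) to its range is invertible for
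  large~\(N\).

  Fix such an~\(N\).  Let~\(\Pi\) be the spectral projection of~\(\bB^2\) for
  \([0,\lambda]\).  The range of \(\Pi F\) is a graded vector bundle~\(E\)
  over~\(Y\) of finite rank, with an action of~\(\sigma\).  The compression
  \(\Psi(u)\) of \(\bH(u)+\bB+\bC\) to~\(E\) is invertible for all \(u\)
  and~\(y\) if~\(\lambda\) is large.  Otherwise, there would be unit vectors in
  its kernel for a sequence \(\lambda\to\infty\).  They are bounded in the
  graph norm of~\(\bB\), which has compact resolvent.  A subsequence would
  converge to a unit vector in the kernel of one of the invertible operators
  above.

  We obtain a smooth \(\sigma\)-equivariant automorphism
  \(A\defeq\Psi(1)^{-1}\Psi(u)\) of the even part~\(E^+\) over
  \(D^{m+1}\times Y\).  Let~\(\nabla\) be the Grassmann connection on~\(E^+\).
  Let \(\ch_\sigma(A)\) be the Chern--Simons form of the Chern character for
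  the linear path from~\(\nabla\) to \(A^{-1}\nabla A\), formed with the trace
  \(\operatorname{Tr}(\sigma\,\cdot\,)\).  This form is closed.  So Stokes'
  Theorem gives
  \begin{equation}
    \label{eq:Stokes}
    \int_{S^m\times Y}\ch_\sigma(A)=0.
  \end{equation}
  Over \(S^m\times Y\), the form is compactly supported in the tubes
  \(M_d\times\R^{m-d}\times Y\).

  \emph{Step 3: localisation to the diagonal.}
  Fix \(\tilde z\in\tilde M\) over \(z\in M\), and let
  \(J\defeq\{j\mid z\in\supp\phi_j\}\).  Partition \(G\times\{1,\dotsc,p\}\)
  into blocks of two kinds: the translates of
  \(\{(g_j(\tilde z),j)\mid j\in J\}\), and the singletons \(\{(g,j)\}\) with
  \(j\notin J\).  Over a neighbourhood of~\(z\), the operator~\(u\) preserves
  the blocks and equals~\(1\) on those of the second kind.  By (a) and~(b) in
  Lemma~\ref{lem:main}, the triple \((E,\nabla,\Psi)\) splits there as a direct
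  sum over the \(G\)-orbits of \(N\)-tuples of blocks.  The shift permutes the
  summands, and only the fixed ones contribute to \(\ch_\sigma(A)\).

  If the shift acts on a tuple as some \(g\in G\), then~\(g^N\) fixes a block.
  So \(g^N=1\), and hence \(g=1\).  Thus only constant tuples contribute.  We
  have \(A=1\) on constant tuples of the second kind.  One summand remains.  On
  it, \(\mu_x=\frac1N\sum_i\delta_{g_{j_i}(\tilde z)}\) with \(j_i\in J\), and
  this measure lies in~\(P_1\).  So there \(\bC=0\) and \(T_i=1\).

  We describe this summand by a model that is defined on the whole tube.
  Choose smooth \(G\)-maps \(\iota_j\colon\tilde M\to P_1\) such that
  \(\iota_j(\tilde z)\) is supported in \(\{g_l(\tilde z)\mid z\in O_l\}\) and
  equals \(\delta_{g_j(\tilde z)}\) for~\(z\) near \(\supp\phi_j\).  Decompose
  \[
  (\C^{n|n})^{\hot N}\hot\Pi\mathcal K^{\hot N}\hot\Lambda_N\otimes\C^l
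  \]
  according to \((j_1,\dotsc,j_N)\in\{1,\dotsc,p\}^N\).  Let~\(\bar F\) be the
  projection that acts on this summand by
  \(F\bigl(\frac1N\sum_i\iota_{j_i}(\tilde z),y\bigr)\).  Let
  \(\bar u\in\textup U(n)\) be the image of~\(u\) in the trivial representation
  of~\(G\).  Let \(\bar\Psi(\bar u)\) be the compression of
  \(\sum_i(h_{\bar u})_i+\bB\) by~\(\bar F\).  The uncompressed operator has
  square at least~\(N\), and its commutator with~\(\bar F\) is \(O(1)\).  So
  \(\bar\Psi(\bar u)\) is invertible if~\(N\) is large.  Let
  \(\bar A\defeq\bar\Psi(1)^{-1}\bar\Psi(\bar u)\).

  Near~\(z\), the model splits according to the partition of
  \(\{1,\dotsc,p\}\) into~\(J\) and singletons.  Again only one summand
  contributes, and it is the one found above.  Hence
  \(\ch_\sigma(A)=\ch_\sigma(\bar A)\) on the tubes.

  \emph{Step 4: evaluation.}
  Deform all~\(\iota_j\) linearly to \(\iota\defeq\iota_1\).  The estimate for
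  \(\bar\Psi\) holds along this homotopy.  Then deform the unit vector
  \((\phi_j)\) to a constant one through vectors with non-negative entries.
  Both homotopies keep \(\bar A=1\) outside a compact subset of the tube.  They
  turn~\(\bar A\) into the tensor product of the identity on \(\iota^*F\) with
  an automorphism~\(A_d\) over \(\R^{m-d}\).  So the tube around~\(M_d\)
  contributes
  \[
  \pm\int_{\R^{m-d}}\ch_\sigma(A_d)\cdot\int_{M_d\times Y}\ch(\iota^*F)
  \]
  to~\eqref{eq:Stokes}.

  Put \(2k\defeq m-d+1\).  The suspension of~\(A_d\) is the equivariant
  \(\K\)-theory class on \(\R^{m-d}\times(0,1)\cong\C^k\) given by the linear
  path between the two operators that define~\(A_d\).  This class is a product
  of three factors.  The first is the \(N\)th tensor power of the Bott element
  \((1-s)+sb_d\).  The tensor power depends only on the \(\K\)-theory class
  (\cite{Atiyah}).  So it is the Bott element times the exterior algebra of
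  \(\C^k\otimes\R^N_0\), on which~\(\sigma\) has supertrace
  \(\det(1-\sigma)=N^k\).  The second factor is \(\Pi\mathcal K^{\hot N}\).
  The supertrace of~\(\sigma\) on it equals that on \((\ker B)^{\hot N}\),
  which is \(\operatorname{index}B=1\).  The third factor is~\(\Lambda_N\),
  with supertrace~\(N^q\).  So~\eqref{eq:Stokes} becomes
  \[
  \sum_d\pm N^{q+(m-d+1)/2}\int_{M_d\times Y}\ch(\iota^*F)=0.
  \]
  This holds for all large odd~\(N\).  Therefore, each integral vanishes.

  Since~\(\iota\) is equivariant, the map \(M\to BG\) factors up to homotopy
  through the classifying map \(G\backslash P_\rho\to BG\).  The image of the
  latter lies in a finite subcomplex.  Let \(\omega\in H^d(BG;\Q)\).  The
  product of~\(\omega\) with the orientation class of~\(Y\) has even degree.
  So its pull-back to \((G\backslash P_\rho)\times Y\) is a rational linear
  combination of Chern characters of vector bundles.  Hence
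  \(\langle\omega,[M_d]\rangle=0\).
\end{proof}

\section{Assembly and the first Betti number of expanders}

\begin{definition}
  \label{def:expander}
  An \emph{expander in} a countable group~\(G\) is a sequence of finite
  graphs~\(X_n\), of bounded degree and with Cheeger constants bounded away
  from~\(0\), together with uniformly Lipschitz maps \(f_n\colon X_n\to G\)
  such that the images \(Z_n\defeq f_n(X_n)\) satisfy \(\abs{Z_n}\to\infty\)
  and all fibres of~\(f_n\) have \(O(\abs{X_n}/\abs{Z_n})\) elements.
\end{definition}

For large~\(R\), the map~\(f_n\) is a simplicial map to the Rips complex
\(\Rips_RZ_n\).  So~\eqref{eq:betti} makes sense.  The number~\(\beta_1\) does
not depend on the proper left invariant metric on~\(G\).

\begin{theorem}
  \label{the:betti}
  Let~\(G\) be a countable torsion-free group.  If each expander in~\(G\) has
  \(\beta_1>0\), then the assembly map~\eqref{eq:assembly} is injective.
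\end{theorem}

\begin{proof}
  The hypothesis passes to subgroups.  By Theorem~\ref{the:criterion}, it
  suffices to find an expander with \(\beta_1=0\) in a finitely generated group
  \((G,S)\) that is not unfoldable.  Let Definition~\ref{def:unfoldable} fail
  for \(K\) and~\(R\).  It fails, in particular, with \(W=D\).  So there are
  \(K\)-concentrated measures~\(\mu\) of arbitrarily large radius for which no
  \(U\) and~\(\theta\) exist.  We construct one graph from each such~\(\mu\).
  Implied constants depend only on \(K\), \(R\) and~\(S\).

  Take \(C\) and~\(M\) from Lemma~\ref{lem:density}, and let
  \[
  Z\defeq\{x\mid\mu(x)\ge1/(CM)\},\qquad
  Z_0\defeq\{x\in Z\mid\mu(x)\le C/M\}.
  \]
  Then \(\abs Z\le CM\), and \(M\to\infty\) with the radius
  by~\eqref{eq:atoms}.  Let \(\ell\defeq\lceil5C^2\sqrt K\rceil\) and
  \(R'\defeq\max\{R,\ell\}\).  Let~\(Z^+\) be the \(R'\)-neighbourhood of~\(Z\)
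  and let \(P\defeq\Rips_{2R'}Z^+\).  Choose a simplicial
  \(1\)-cocycle~\(\theta\) on~\(P\) with values in \(\Z^k\subseteq F_2^k\) whose
  periods give an isomorphism \(H_1(P;\Q)\cong\Q^k\).  We use it on the edges
  of~\(G\) inside~\(Z^+\) and extend it trivially.  This is an admissible
  connection.  It is \(R\)-flat on~\(Z\) because each \(R'\)-ball with centre
  in~\(Z\) is a simplex of~\(P\).

  By~\eqref{eq:window}, condition~(a) in Definition~\ref{def:unfoldable} holds
  near~\(\mu\).  Thus~(b) fails arbitrarily close to~\(\mu\).  We get a
  \(K\)-concentrated measure~\(\nu\) on~\(G_\theta\) whose projection~\(\mu'\)
  satisfies \(\mu'(Z_0)>9/10\) and \(\mu'\le2C/M\) on~\(Z_0\).  Apply
  Lemma~\ref{lem:density} to~\(\nu\), with the same~\(C\) and some~\(M'\).  Let
  \(X_0\) be the set of points over~\(Z_0\) whose mass lies between \(1/(CM')\)
  and \(C/M'\).  Then \(\nu(X_0)\ge4/5\), so that \(\abs{X_0}\ge4M'/(5C)\).  A
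  subset with at least \(\abs{X_0}/4\) points has measure at least
  \(1/(5C^2)\).  By~\eqref{eq:cheb}, any two such subsets have distance at
  most~\(\ell\) in~\(G_\theta\).

  Join points of~\(X_0\) at distance at most~\(\ell\), and apply
  Lemma~\ref{lem:extract} to the normalised counting measure.  We get a
  graph~\(X\) of bounded degree with Cheeger constant at least \(1/10\) and
  \(\abs X\ge3M'/(5C)\).  The projection \(f\colon X\to Z\) is
  \(\ell\)-Lipschitz, and its fibres have at most \(2C^2M'/M\) points.  So
  \[
  3M/(10C^3)\le\abs{f(X)}\le CM.
  \]
  Hence these graphs form an expander in~\(G\).  Each edge of~\(X\) comes from
  a path in~\(G_\theta\) whose projection stays in a simplex of~\(P\).
  So~\(\theta\) vanishes on the image of each cycle in~\(X\).  That is, the map
  \(H_1(X;\Q)\to H_1(P;\Q)\) is zero.

  It remains to pass from~\(P\) to a Rips complex of \(f(X)\).  Let \(L\ge1\).
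  The measure \(\mu(f(X))\) is bounded below.  By~\eqref{eq:cheb}, only
  \(O(M/L^2)\) points of~\(Z\) have distance greater than~\(L\) from \(f(X)\).
  Let \(P'\subseteq P\) be spanned by the vertices within \(L+R'\) of \(f(X)\).
  It misses \(O(M/L^2)\) triangles of~\(P\).  So the kernel of
  \(H_1(P';\Q)\to H_1(P;\Q)\) has dimension \(O(M/L^2)\), and it contains the
  image of \(H_1(X;\Q)\).  A nearest point projection maps~\(P'\) simplicially
  to \(\Rips_{2L+4R'}f(X)\) and fixes \(f(X)\).  Thus \(\beta_1=O(1/L^2)\) for
  all~\(L\), that is, \(\beta_1=0\).
\end{proof}

The hypothesis of Theorem~\ref{the:betti} is not stable under products,
because a product of two expanders has \(\beta_1=0\).  In the next section, we
therefore check Definition~\ref{def:unfoldable} with a different choice
of~\(W\).

\section{Applications to extensions and groups acting on trees}

Free limits and the class~\(\mathfrak M\) were defined in the introduction.

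\begin{example}
  \label{exa:Osajda}
  Osajda~\cite{Osajda} labels suitable expanders \(\Theta_1,\Theta_2,\dotsc\)
  of large girth by a finite alphabet, such that the labelling is reduced and
  any simple path in~\(\Theta_j\) of length at least
  \(\operatorname{girth}(\Theta_j)/24\) is determined by its label.  Let~\(Q\)
  be the group whose relators are the labels of all closed paths, and
  let~\(Q_i\) be defined by \(\Theta_1,\dotsc,\Theta_i\) only.  The
  groups~\(Q_i\) are hyperbolic, and~\(Q\) is torsion-free and contains
  the~\(\Theta_j\) isometrically (\cite{Gruber,Osajda}).

  We check that~\(Q\) is a free limit.  The kernel of \(Q_i\to Q\) is the
  fundamental group of the Cayley graph of~\(Q\) with cones attached to the
  translates of \(\Theta_1,\dotsc,\Theta_i\).  Well-order the translates of
  all~\(\Theta_j\) compatibly with their distance from a base point in the
  graph where all of them are coned off.  Then each translate meets the union
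  of the earlier ones inside a subtree of itself
  (\cite[\S2, Step~2]{Yu26}).  So our space is built by attaching graphs and
  contractible complexes along forests.  Its fundamental group is free by van
  Kampen's Theorem.  This is a form of the Cohen--Lyndon property
  (compare~\cite{Arenas}).
\end{example}

We call a sequence of probability measures~\(\mu_n\) on a countable group
\emph{diffuse} if its largest atoms tend to~\(0\).  We call it
\emph{concentrated} if for each \(\eta>0\) there is~\(L\) such that, for
all~\(n\), any two sets of \(\mu_n\)-measure at least~\(\eta\) have distance at
most~\(L\).  Concentration is preserved by left translations, by group
homomorphisms, and by conditioning on sets whose measures are bounded below.

\begin{lemma}
  \label{lem:subquotient}
  Let \(G\in\mathfrak M\).  There is a countable set of homomorphisms
  \(\phi\colon H\to Q\) from subgroups \(H\subseteq G\) to free limits with the
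  following property.  Each diffuse concentrated sequence on~\(G\) has a
  subsequence~\((\mu_n)\) for which there are~\(\phi\) in this set and
  \(x_n\in G\), such that \(\inf_n\mu_n(x_nH)>0\) and the images under~\(\phi\)
  of the measures \(x_n^{-1}\mu_n\), conditioned on~\(H\), are diffuse.
\end{lemma}

\begin{proof}
  For a free limit, take the identity map.  We check that the property is
  preserved by the operations that define~\(\mathfrak M\).  For a subgroup,
  restrict the homomorphisms.

  Let \(G'\subseteq G\) be a normal subgroup such that \(G'\) and \(G/G'\) have
  the property.  If the images of the~\(\mu_n\) in \(G/G'\) have a diffuse
  subsequence, use the pull-backs of the homomorphisms for \(G/G'\).
  Otherwise, some cosets of~\(G'\) have measures bounded below.  Conditioning
  and translating gives a diffuse concentrated sequence on~\(G'\), and we use
  the homomorphisms for~\(G'\).

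  Let~\(G\) act on a tree, which we may assume to be countable, and let the
  vertex stabilisers have the property.  Fix a vertex~\(o\).  Take~\(L\) for
  \(\eta=1/5\).  Let~\(E\) be the finite set of vertices on the geodesics
  \([o,go]\) with \(d(1,g)\le L\).  Push~\(\mu_n\) to the tree by
  \(x\mapsto xo\).  Let~\(v\) be a median, that is, a vertex whose
  complementary components all have measure at most \(1/2\).  Let
  \(Y\defeq\{x\in G\mid x^{-1}v\in E\}\).  The components divide
  \(G\setminus Y\) into sets of measure at most \(1/2\) and mutual distance
  greater than~\(L\).  If \(\mu_n(Y)<1/10\), then we can group these into two
  sets of measure at least \(1/5\), which is impossible.  So
  \(\mu_n(Y)\ge1/10\).  The set~\(Y\) is a union of at most~\(\abs E\) left
  cosets of stabilisers of vertices in~\(E\).  Along a subsequence, cosets of
  one stabiliser therefore have measures bounded below.  Now argue as
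  for~\(G'\).
\end{proof}

\begin{theorem}
  \label{the:class}
  The assembly map~\eqref{eq:assembly} is injective for each torsion-free group
  in~\(\mathfrak M\).
\end{theorem}

\begin{proof}
  By Theorem~\ref{the:criterion}, it suffices to show that a finitely generated
  torsion-free group \((G,S)\) in~\(\mathfrak M\) is unfoldable.  Fix \(K\)
  and~\(R\).  We write \(N_L(A)\) for the \(L\)-neighbourhood of
  \(A\subseteq G\).

  List all pairs \((\phi_j\colon H_j\to Q^{(j)},c_j)\) for \(j\ge1\),
  where~\(\phi_j\) comes from Lemma~\ref{lem:subquotient} and
  \(c_j\in\{1,1/2,1/3,\dotsc\}\).  Let \(\eta_j\defeq2^{-j}c_j/10\), and
  choose~\(L_j\) with \(K/(c_jL_j^2)<\eta_j\).  Let \(W(\mu)\) be the
  intersection of \(D(\mu)\) with all the sets \(N_{L_j}(xH_j)\) for which
  \begin{equation}
    \label{eq:heavy}
    \mu(xH_j)>c_j,\qquad\mu\bigl(G\setminus N_{L_j}(xH_j)\bigr)<\eta_j.
  \end{equation}
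  For each~\(j\), at most \(1/c_j\) cosets occur.  So \(\mu(W(\mu))\ge4/5\).
  The map~\(W\) is equivariant.

  Suppose that no~\(\rho\) works with this~\(W\).  Then there are
  \(K\)-concentrated measures~\(\mu_n\) with \(\rad(\mu_n)\to\infty\) for which
  no \(U\) and~\(\theta\) exist.  This sequence is concentrated and diffuse by
  \eqref{eq:cheb} and~\eqref{eq:atoms}.  We pass to a subsequence and translate
  as in Lemma~\ref{lem:subquotient}.  This yields an index~\(j\), which we drop
  from the notation, such that \(\mu_n(H)>c\) and the largest atoms of
  \(\phi_*(\mu_n|_H)\) tend to~\(0\).  By~\eqref{eq:cheb}, both inequalities
  in~\eqref{eq:heavy} hold for~\(\mu_n\) and the coset~\(H\).  They persist
  near~\(\mu_n\).  Together with~\eqref{eq:window}, this gives a finite set
  \(Z_n\subseteq N_L(H)\) that contains \(W(\mu')\) for all~\(\mu'\)
  near~\(\mu_n\).

  Let \(\ell\defeq\lceil6\sqrt K\rceil\), \(R'\defeq\max\{R,\ell\}\), and
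  \(Y\defeq N_{L+R'}(H)\).  The left action of~\(H\) on~\(Y\) is free and has
  finitely many orbits.  Extend~\(\phi\) to an equivariant map
  \(p\colon Y\to Q\).  For each~\(r\), the elements \(p(x)^{-1}p(y)\) with
  \(d(x,y)\le r\) form a finite set~\(T_r\).  The largest atoms of
  \(p_*(\mu_n|_Y)\) tend to~\(0\).  Indeed, suppose that a fibre of~\(p\) has
  measure at least~\(\eta\).  By~\eqref{eq:cheb}, half of the mass of~\(H\) lies
  within a distance~\(r\) of this fibre, where~\(r\) depends only on \(K\),
  \(c\) and~\(\eta\).  This part of~\(H\) is mapped to at most~\(\abs{T_r}\)
  points.  That is impossible for large~\(n\).

  Write \(Q=\varinjlim Q_i\) as in the definition of a free limit.  Fix~\(i\)
  so large that there is a section \(s\colon T_{2R'}\to Q_i\) with
  \(s(ab)=s(a)s(b)\) whenever \(a,b,ab\in T_{2R'}\).  Choose any lifting
  \(\tilde p\colon Y\to Q_i\) of~\(p\).  On the edges inside \(N_{R'}(Z_n)\),
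  let
  \[
  \theta(x,y)\defeq\tilde p(x)\,s\bigl(p(x)^{-1}p(y)\bigr)\,\tilde p(y)^{-1}
  \in\ker(Q_i\to Q),
  \]
  and let \(\theta\defeq1\) on the other edges.  These finitely many values
  generate a free group~\(\Gamma_0\), which we embed in~\(F_2\).  So~\(\theta\)
  is admissible.  It is \(R\)-flat on~\(Z_n\) by the choice of~\(s\).  Thus
  condition~(a) in Definition~\ref{def:unfoldable} holds near~\(\mu_n\).

  Hence there is a \(K\)-concentrated measure~\(\nu\) on~\(G_\theta\) whose
  projection~\(\mu'\) satisfies \(\norm{\mu'-\mu_n}\le1/n\) and
  \(\mu'(Z_n)\ge4/5\).  It is carried by one component.  After a right
  translation, it is carried by \(G\times\Gamma_0\).  The map
  \[
  \hat p\colon N_{R'}(Z_n)\times\Gamma_0\to Q_i,\qquad
  (x,\gamma)\mapsto\gamma^{-1}\tilde p(x),
  \]
  lifts~\(p\).  It maps the ends of an edge to points that differ by an element
  of \(s(T_1)\).  So there is~\(L'\), independent of~\(n\), such that points
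  over~\(Z_n\) at distance at most~\(\ell\) in~\(G_\theta\) have images at
  distance at most~\(L'\).

  Condition~\(\nu\) on a finite set over~\(Z_n\) of measure at least \(3/4\),
  and push it forward by~\(\hat p\).  The largest atom of the resulting measure
  on~\(Q_i\) tends to~\(0\) for \(n\to\infty\).  So Lemma~\ref{lem:Hilbert}
  applies for large~\(n\).  It gives two subsets of~\(G_\theta\) of
  \(\nu\)-measure at least \(3/16\) and distance greater than~\(\ell\).  This
  contradicts~\eqref{eq:cheb} because \((3/16)^2\ell^2>K\).
\end{proof}

\begin{corollary}
  Each finitely generated, recursively presented, torsion-free group
  in~\(\mathfrak M\) embeds in a finitely presented torsion-free group, all of
  whose subgroups satisfy the maximal strong Novikov conjecture.
\end{corollary}

\begin{proof}
  The proof of Higman's embedding theorem in \cite[Chapter~IV.7]{LS} builds the
  finitely presented group from the given group and from free groups.  It uses
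  finitely many direct products, amalgamated free products, and HNN extensions.
  These operations preserve torsion-freeness and membership
  in~\(\mathfrak M\).
\end{proof}

The groups in Example~\ref{exa:Osajda} may be chosen recursively presented
(\cite{Osajda}).  The resulting finitely presented groups contain coarsely
embedded expanders.  So they embed coarsely neither in Hilbert space nor,
by~\cite{Braga}, in any Banach space with Property~(H).

\begin{thebibliography}{99}

\bibitem{Arenas}
M.~Arenas, \emph{Asphericity of cubical presentations: the general case},
arXiv:2410.16390.

\bibitem{Atiyah}
M.~F.~Atiyah, \emph{Power operations in \(K\)-theory}, Quart. J. Math. Oxford
Ser.~(2) \textbf{17} (1966), 165--193.

\bibitem{BEL}
A.~Bartels, S.~Echterhoff, and W.~L\"uck, \emph{Inheritance of isomorphism
conjectures under colimits}, \(K\)-theory and noncommutative geometry, Eur.
Math. Soc., Z\"urich, 2008, pp.~41--70.

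\bibitem{Braga}
B.~M.~Braga, C.~Gartland, G.~Lancien, P.~Motakis, E.~Perneck\'a, and
Th.~Schlumprecht, \emph{Expanders prevent Property~(H)}, arXiv:2609.22416.

\bibitem{Deng}
J.~Deng, \emph{The Novikov conjecture and extensions of coarsely embeddable
groups}, J. Noncommut. Geom. \textbf{16} (2022), 265--310.

\bibitem{EM}
H.~Emerson and R.~Meyer, \emph{Coarse and equivariant co-assembly maps},
arXiv:math/0611610.

\bibitem{Engel}
A.~Engel, \emph{\(\lim^1\)-Pairings between coarse co-assembly and assembly},
arXiv:2612.22182.

\bibitem{Gruber}
D.~Gruber, \emph{Groups with graphical \(C(6)\) and \(C(7)\) small cancellation
presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2051--2078.

\bibitem{HS}
B.~Hanke and T.~Schick, \emph{The strong Novikov conjecture for low degree
cohomology}, Geom. Dedicata \textbf{135} (2008), 119--127.

\bibitem{HK}
N.~Higson and G.~Kasparov, \emph{\(E\)-theory and \(KK\)-theory for groups
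which act properly and isometrically on Hilbert space}, Invent. Math.
\textbf{144} (2001), 23--74.

\bibitem{Hume}
D.~Hume, \emph{A continuum of expanders}, Fund. Math. \textbf{238} (2017),
143--152.

\bibitem{Kasparov}
G.~G.~Kasparov, \emph{Equivariant \(KK\)-theory and the Novikov conjecture},
Invent. Math. \textbf{91} (1988), 147--201.

\bibitem{KY}
G.~Kasparov and G.~Yu, \emph{The Novikov conjecture and geometry of Banach
spaces}, Geom. Topol. \textbf{16} (2012), 1859--1880.

\bibitem{LS}
R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial group theory}, Springer,
Berlin, 1977.

\bibitem{OA1}
OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes
injectivity}, preprint, 2026, github.com/openai/math.

\bibitem{OA2}
OpenAI, \emph{Failure of rational injectivity for maximal coarse assembly},
preprint, 2026, github.com/openai/math.

\bibitem{Osajda}
D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and
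applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Ozawa}
N.~Ozawa, \emph{About the Connes embedding conjecture: algebraic approaches},
Jpn. J. Math. \textbf{8} (2013), 147--183.

\bibitem{Rosenberg}
J.~Rosenberg, \emph{\(C^*\)-algebras, positive scalar curvature, and the
Novikov conjecture}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{58}
(1983), 197--212.

\bibitem{STY}
G.~Skandalis, J.-L.~Tu, and G.~Yu, \emph{The coarse Baum--Connes conjecture and
groupoids}, Topology \textbf{41} (2002), 807--834.

\bibitem{WY}
R.~Willett and G.~Yu, \emph{Higher index theory for certain expanders and
Gromov monster groups I, II}, arXiv:1012.4150 and arXiv:1012.4151.

\bibitem{Yu}
G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a
uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000),
201--240.

\bibitem{Yu26}
G.~Yu, \emph{Projections in reduced group \(C^*\)-algebras with prescribed
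trace values in \((0,1)\)}, arXiv:2610.35674.

\end{thebibliography}
\end{document}
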